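\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}

\begin{document}

\title{Approximate duality in abelian groups of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the approximate duality conjecture with the conjectured bound. That is, if the inner product has bias at least $\epsilon$ on $A\times B$, where $A,B\subseteq\mathbb{F}_2^n$, then it is constant on a subset $A'\times B'$ of relative size $2^{-O(\sqrt{n\log(1/\epsilon)})}$. The same holds in all finite abelian groups of bounded exponent. The main step is an inverse theorem for $k$-fold sums whose constants do not depend on $k$.
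\end{abstract}
\maketitle

\section{Introduction}

Two sets $A,B\subseteq\mathbb{F}_2^n$ are called \textit{$\epsilon$-approximately dual} if the average of $(-1)^{\langle a,b\rangle}$ over $A\times B$ has absolute value at least $\epsilon$. Ben-Sasson and Ron-Zewi \cite{BR}, in their work on two-source extractors, conjectured that such sets have large subsets $A'$ and $B'$ with $\langle a,b\rangle$ constant on $A'\times B'$. In its strong form, stated by Lovett \cite{Lovett}, the \textit{approximate duality conjecture} asserts that $|A|/|A'|$ and $|B|/|B'|$ can be taken to be at most $2^{O(\sqrt{n\log(1/\epsilon)})}$. For fixed $\epsilon<1$ this would be best possible, as the vectors of weight $c\sqrt n$ show \cite{Lovett}.

The strongest earlier result known to us is due to Ben-Sasson, Lovett, and Ron-Zewi \cite{BLR}, who were motivated by the log-rank conjecture. For $\epsilon\geq2^{-\sqrt n}$ they obtained the bound $2^{O(n/\log n)}$. Bhowmick, Dvir, and Lovett \cite{BDL} adapted the argument to $\mathbb{Z}_q^n$ and applied it to matching vector families. Both papers assumed the polynomial Freiman--Ruzsa conjecture in bounded exponent, which is now a theorem of Gowers, Green, Manners, and Tao \cite{GGMT1,GGMT2}.

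Our main result establishes the conjecture for every $\epsilon$ and every bounded exponent. Throughout the paper $q\geq2$ is a fixed integer, $G$ is a finite abelian group with $qG=0$, and $\widehat G$ is its group of characters. Logarithms are to base $2$. All constants, explicit or implied, may depend on $q$ but not otherwise on $G$.

\begin{theorem}\label{main}
There is a constant $C$ with the following property. If $\mu$ and $\nu$ are probability measures on $G$ and $\widehat G$ with $|\sum_{a,\gamma}\mu(a)\nu(\gamma)\gamma(a)|\geq\epsilon>0$, then there are sets $A'\subseteq G$ and $B'\subseteq\widehat G$ such that $\gamma(a)$ is constant on $A'\times B'$ and
$$\mu(A')\,\nu(B')\geq2^{-C\sqrt{\log|G|\,\log(1/\epsilon)}}.$$
\end{theorem}

The conjecture is the case where $q=2$ and $\mu,\nu$ are uniform on $A,B$.

The plan of the proof comes from the work of Dona, Mar\'oti, and Pyber \cite{DMP} on finite simple groups. To bound $|AB|$ from below for a normal set $B$, they use a Pl\"unnecke inequality to pass to $B^k$, with $k$ comparable to $\log|A|/\log|B|$, and then apply a growth estimate which is uniform in $k$. We likewise pass to sums of unbounded length. The uniform estimate that we need is the next theorem, in which $\mu^{*k}$ denotes the $k$-fold convolution of $\mu$.

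\begin{theorem}\label{inverse}
For every $\eta>0$ there is a constant $C$ with the following property. If $k\geq1$ and $\mu$ is a probability measure on $G$ with $\|\mu^{*k}\|_\infty\geq2^{-s}$, then some coset $a+W$ of a subgroup $W$ satisfies $\log|W|\leq(1+\eta)s$ and $\mu(a+W)\geq2^{-Cs/k}$.
\end{theorem}

Theorem \ref{main} is deduced from this with H\"older's inequality in the role of Pl\"unnecke's. Pl\"unnecke's inequality itself, used as in \cite{DMP}, gives a polynomial Freiman--Ruzsa theorem for sets of arbitrarily different sizes.

\begin{corollary}\label{asym}
For every $\eta>0$ there is a constant $C$ such that if $K>1$ and $A,B\subseteq G$ are non-empty sets with $|A+B|\leq K|A|$, then at least $K^{-C}|B|$ elements of $B$ lie in one coset of a subgroup of order at most $|A|^{1+\eta}$.
\end{corollary}

We also improve the bound $2^{O(n/\log n)}$ of \cite{BDL} for matching vector families.

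\begin{corollary}\label{MV}
If $u_1,\ldots,u_N,v_1,\ldots,v_N\in\mathbb{Z}_q^n$ are such that $\langle u_i,v_j\rangle=0$ exactly when $i=j$, then $N\leq2^{O(\sqrt n)}$.
\end{corollary}

\section{Correlation in sequences with constant sum}

This section translates the hypothesis of Theorem \ref{inverse} into the language of entropy, and records the one deep result that we use.

All random variables take finitely many values. We write $H$ for entropy, $I$ for mutual information, and $\KL{x}{\lambda}$ for the relative entropy of the law of $x$ with respect to a probability measure $\lambda$. The average of this quantity over the conditional laws of $x$ given a random variable $E$ is denoted by $\KL{x|E}{\lambda}$. We have the standard identities
\begin{align}
\KL{x|E}{\lambda}&=\KL{x}{\lambda}+I(x:E),\label{D1}\\
\KL{(x,x')}{\lambda\otimes\lambda'}&=\KL{x}{\lambda}+\KL{x'}{\lambda'}+I(x:x').\label{D2}
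\end{align}
Relative entropy is convex, and it does not increase when one map is applied to both arguments. If $x$ takes its values in a set $S$, then $\KL{x}{\lambda}\geq-\log\lambda(S)$, with equality when the law of $x$ is $\lambda$ conditioned on $S$.

A \textit{system} of length $k\geq2$ in $G$ is a sequence $y=(y_1,\ldots,y_k)$ of $G$-valued random variables whose sum is constant and whose joint law is invariant under permutations. The common law $\lambda$ of the $y_i$ is its \textit{marginal}. For a set $B$ of indices put $y_B=(y_i)_{i\in B}$. For $0\leq j\leq k$ define
$$t(j)=jH(y_1)-H(y_1,\ldots,y_j),\qquad f(j)=H(y_1+\cdots+y_j),\qquad\kappa=t(k)/k.$$
For every probability measure $\mu$ on $G$ we have
\begin{equation}\label{split}
\KL{(y_1,\ldots,y_j)}{\mu^{\otimes j}}=t(j)+j\KL{\lambda}{\mu}.
\end{equation}
Suppose that $\|\mu^{*k}\|_\infty\geq2^{-s}$. Conditioning $\mu^{\otimes k}$ on the most likely value of the sum then produces a system with
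\begin{equation}\label{initial}
\kappa+\KL{\lambda}{\mu}\leq s/k.
\end{equation}

\begin{lemma}\label{basic}
Every system has the following properties.
\begin{enumerate}[(i)]
\item The differences $t(j+1)-t(j)$ are non-negative and non-decreasing. In particular $t(j)\leq j\kappa$ and $t(j+1)-t(j)\leq k\kappa/(k-j)$.
\item If $B,B'$ are disjoint, then $I(y_B:y_{B'})=t(|B|+|B'|)-t(|B|)-t(|B'|)$.
\item We have $t(j)+t(k-j)+f(j)\leq k\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry $t(j+1)-t(j)=I(y_k:y_1,\ldots,y_j)$, and $t(0)=0$. This gives (i). Part (ii) is immediate from the definition. The sum $y_1+\cdots+y_j$ is a function of the first $j$ terms and also of the last $k-j$ terms, so (iii) follows from (ii).
\end{proof}

The Ruzsa distance of independent $G$-valued random variables $x,x'$ is $d[x;x']=H(x-x')-H(x)/2-H(x')/2$. We quote \cite[Theorem 1.3]{GGMT2}.

\begin{theorem}\label{PFR}
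For any independent $G$-valued $x,x'$ there is a subgroup $U$ such that $d[x;x_U]=O(d[x;x'])$, where $x_U$ is uniform on $U$ and independent of $x$.
\end{theorem}

Below, $U_E$ always denotes a subgroup of $G$ which is a function of the random variable $E$. The next lemma combines Theorem \ref{PFR} with the entropic Balog--Szemer\'edi--Gowers argument of \cite{Tao,GGMT1}.

\begin{lemma}\label{triple}
Let $u+v+w=0$, and suppose that $I(u:v|F)$, $I(u:w|F)$, $I(v:w|F)$ are all at most $\delta$. Put $E=(v,F)$. Then there are subgroups $U_E$ with
$$H(u\bmod U_E\,|\,E)=O(\delta),\qquad\Ex\log|U_E|\leq H(u|F)+O(\delta).$$
\end{lemma}

\begin{proof}
Let $(u',w')$ be a conditionally independent copy of $(u,w)$ given $E$. Since $u-u'=w'-w$, we have
$$I(u:u-u'|F)\leq I(u:w|F)+I(u,w:w'|F)\leq\delta+I(v:w'|F)\leq2\delta.$$
Hence $H(u-u'|E)\leq H(u-u'|F)\leq H(u'|u,F)+2\delta\leq H(u|E)+3\delta$. In other words, the Ruzsa distance of $u$ and $u'$ given $E$ is at most $3\delta$ on average. Apply Theorem \ref{PFR} for each value of $E$. Both claims follow, because $2d[x;x_U]$ is the sum of the two non-negative quantities $H(x-x_U)-\log|U|=H(x\bmod U)$ and $H(x-x_U)-H(x)\geq\log|U|-H(x)$.
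\end{proof}

\section{Growth of partial sums in free systems}

Here we show that the entropy of the partial sums of a system grows almost linearly, provided that no subgroup accounts for much of the entropy of a half-sum.

Let $0<\rho\leq1$ and $x=y_1+\cdots+y_{\lfloor k/2\rfloor}$. We call the system $y$ \textit{$\rho$-free} if
\begin{equation}\label{free}
H(x\,|\,x\bmod U_E,\,E)\leq\rho\,\Ex\log|U_E|+I(x:E)
\end{equation}
for every random variable $E$, coupled with $x$ in any way, and all subgroups $U_E$. This property passes to shorter sums.

\begin{lemma}\label{short}
Let $y$ be $\rho$-free and let $B$ be a set of $b$ indices with $1\leq b\leq k/4$. Let $z$ be the sum of some of the terms of $y_B$, and let $E$ be a function of $y_B$. Then for all subgroups $U_E$ we have
$$H(z\,|\,z\bmod U_E,\,E)\leq\rho\,\Ex\log|U_E|+12b\kappa.$$
\end{lemma}

\begin{proof}
Choose a set $T$ of $\lfloor k/2\rfloor$ indices such that $z$ is the sum over $T\cap B$. Let $x$ and $x_0$ be the sums over $T$ and $T\setminus B$. By symmetry (\ref{free}) holds for this $x$. Conditioning on $x_0$ gives
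\begin{align*}
H(x\,|\,x\bmod U_E,E)&\geq H(z\,|\,z\bmod U_E,E,x_0)\\
&\geq H(z\,|\,z\bmod U_E,E)-I(y_B:x_0).
\end{align*}
As $|T\cup B|\leq3k/4$, Lemma \ref{basic} gives $I(y_B:x_0)\leq t(|T\cup B|)-t(|T\setminus B|)\leq4b\kappa$.

It remains to see that $I(x:E)\leq8b\kappa$. The set $B$ has $N=\lfloor k/(2b)\rfloor\geq k/(4b)$ pairwise disjoint images $B_1,\ldots,B_N$ under permutations preserving $T$. By (\ref{D1}), (\ref{D2}) and Lemma \ref{basic}(iii),
$$N\,I(y_B:x)\leq\sum_{i=1}^N\KL{y_{B_i}|x}{\lambda^{\otimes b}}\leq\KL{y|x}{\lambda^{\otimes k}}=k\kappa+H(x)\leq2k\kappa.$$
Since $I(x:E)\leq I(x:y_B)$, we are done.
\end{proof}

A \textit{pattern} of size $b\leq k/q$ is a pair $P=(z,F)$, where $z$ is the sum of some of $y_1,\ldots,y_b$ and $F$ is a function of $(y_1,\ldots,y_b)$. Evaluating the same two functions on $q$ disjoint blocks of $b$ indices gives copies $(z_1,F_1),\ldots,(z_q,F_q)$ of $P$. We put
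$$h(P)=H(z|F),\qquad h^+(P)=H(z_1+\cdots+z_q\,|\,F_1,\ldots,F_q),$$
and $\Phi(P)=qh(P)-h^+(P)$. The copies are almost independent. Indeed, Lemma \ref{basic} shows that $\sum_iH(z_i,F_i)$ exceeds the joint entropy of the $q$ pairs by at most $t(qb)\leq qb\kappa$. Consequently
\begin{equation}\label{almost}
qh(P)-qb\kappa\leq H(z_1,\ldots,z_q\,|\,F_1,\ldots,F_q)\leq qh(P).
\end{equation}

The next proof uses the $q\times q$ array and the three weighted sums introduced in \cite{GGMT2}. As far as we know, the method of \cite{GGMT1} was first carried to the range of almost maximal doubling by A.~Cohen, for subsets of $\mathbb{F}_2^n$. We need a statement of that kind for dependent summands, and we prove it directly.

\begin{proposition}\label{loss}
For every $\theta>0$ there are $\rho>0$ and $C_\theta$ such that, in any $\rho$-free system, every pattern $P$ of size $b$ satisfies $\Phi(P)\leq\theta h(P)+C_\theta b\kappa$.
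\end{proposition}

\begin{proof}
The statement is trivial for $\theta=q$. Thus it suffices to assume it for $\theta$ and to deduce it for $(1-c)\theta$, where $c>0$ depends only on $q$. We are free to decrease $\rho$. Write $h,h^+,\Phi$ for the three quantities attached to $P$. If $q^2b>k/4$, then $\Phi\leq qh\leq qk\kappa\leq4q^3b\kappa$ by Lemma \ref{basic}(iii). Assume therefore that $q^2b\leq k/4$.

Take copies $(z_{ij},F_{ij})$ of $P$ on disjoint blocks, for $0\leq i,j<q$. Let $\mathbf{F}$ be the family of all $F_{ij}$. Put $r_i=\sum_jz_{ij}$, $c_j=\sum_iz_{ij}$ and $S=\sum_{i,j}z_{ij}$. Let $\mathbf{r}=(r_i)$, $\mathbf{c}=(c_j)$ and
$$J=I(\mathbf{r}:\mathbf{c}\,|\,S,\mathbf{F}).$$

We first bound $J$ from above. Let $\mathbf{F}_j=(F_{ij})_i$. Column $j$ carries one copy of each of the following $q$ patterns of size $qb$:
$$P_0=(c_j,\mathbf{F}_j),\qquad P_i=\big(z_{ij},(c_j,z_{1j},\ldots,z_{i-1,j},\mathbf{F}_j)\big)\quad(1\leq i<q).$$
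By the chain rule and (\ref{almost}) we have $qh-qb\kappa\leq\sum_ih(P_i)\leq qh$. Moreover $h^+(P_0)=H(S|\mathbf{F})$, and $h^+(P_i)\leq H(r_i|\mathbf{c},r_1,\ldots,r_{i-1},\mathbf{F})$ for $i\geq1$. Hence
$$\sum_ih^+(P_i)\leq H(S|\mathbf{F})+H(\mathbf{r}|\mathbf{c},\mathbf{F})=H(\mathbf{r}|\mathbf{F})-J\leq qh^+-J.$$
It follows that $\sum_i\Phi(P_i)\geq q\Phi+J-q^2b\kappa$. Applying our assumption to each $P_i$, we obtain
\begin{equation}\label{upper}
\Phi+J/q\leq\theta h+(C_\theta+1)qb\kappa.
\end{equation}

Next we bound $J$ from below. Put
$$u=\sum_{i,j}iz_{ij},\qquad v=\sum_{i,j}jz_{ij},\qquad w=-\sum_{i,j}(i+j)z_{ij}.$$
Here $u$ is a function of the row sums and $v$ is a function of the column sums. Since $qG=0$, the variable $w$ is a function of the sums along the diagonals, that is, along the level sets of $i+j$ modulo $q$. Any two of these three partitions of the array can be mapped to the rows and the columns by a permutation of the cells. Thus any two of $u,v,w$ have mutual information at most $J$ given $(S,\mathbf{F})$. Lemma \ref{triple} provides subgroups $U_E$, where $E=(v,S,\mathbf{F})$, with
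$$H(u\bmod U_E\,|\,E)=O(J),\qquad\Ex\log|U_E|\leq q^2h+O(J).$$
Let $E'=(E,r_2,\ldots,r_{q-1})$. Then $u-r_1$ is a function of $E'$, so $H(r_1\bmod U_E|E')=O(J)$. Lemma \ref{short}, applied to $r_1$ and $E'$, now yields
\begin{equation}\label{rowup}
H(r_1|E')=O(J+\rho h+b\kappa).
\end{equation}

On the other hand $H(r_1|E')\geq H(r_1|r_2,\ldots,r_{q-1},S,\mathbf{F})-J$. Consider the $q$ cells $(1,0),(0,1),\ldots,(0,q-1)$. Let $\sigma$ be the sum of their entries and let $F^*$ be the family of their labels $F_{ij}$. Conditioning further on $\sigma$ and on the entries of all other cells, and then using Lemma \ref{basic}(ii), we get
$$H(r_1|r_2,\ldots,r_{q-1},S,\mathbf{F})\geq H(z_{10}|\sigma,F^*)-t(q^2b).$$
By symmetry $qH(z_{10}|\sigma,F^*)$ is at least the joint entropy of these $q$ entries given $(\sigma,F^*)$, which is at least $\Phi-qb\kappa$ by (\ref{almost}). Together with (\ref{rowup}) this shows that
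$$\Phi\leq C_0(J/q+\rho h+b\kappa),$$
where $C_0$ depends only on $q$. Substituting into (\ref{upper}) gives
$$(1+1/C_0)\Phi\leq(\theta+\rho)h+\big((C_\theta+1)q+1\big)b\kappa.$$
Choosing $\rho\leq\theta/(2C_0)$ completes the proof.
\end{proof}

Only the following consequence will be used later.

\begin{corollary}\label{growth}
For every $\beta\in(0,1]$ there are $\rho>0$ and $L_\beta$ such that every $\rho$-free system satisfies $f(j)\leq L_\beta(k/j)^\beta j\kappa$ for $1\leq j\leq k$.
\end{corollary}

\begin{proof}
Define $\theta$ by $q-\theta=q^{1-\beta/2}$, and take $\rho$ and $C_\theta$ from Proposition \ref{loss}. Choose $L_\beta\geq q$ with $(1-q^{-\beta/2})L_\beta\geq C_\theta$. We use downward induction on $j$. If $qj>k$, then $f(j)\leq k\kappa\leq qj\kappa$. Otherwise we apply the proposition to $z=y_1+\cdots+y_j$ and a constant $F$, and obtain
$$f(j)\leq q^{\beta/2-1}\big(f(qj)+C_\theta j\kappa\big)\leq\big(q^{-\beta/2}L_\beta+C_\theta\big)(k/j)^\beta j\kappa.$$
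The claim follows from the choice of $L_\beta$.
\end{proof}

\section{Concentration of long sums on a coset}

In this section we prove Theorem \ref{inverse}. We begin with a version that allows a large constant in place of $1+\eta$.

The proof compares two ways of changing the length of a system. When lengthening is allowed, $\kappa$ can be reduced by a fixed power of the ratio of the lengths. By Corollary \ref{growth}, shortening increases $\kappa$ only by an arbitrarily small power of that ratio, once a suitable subgroup has been factored out. An extremal choice therefore has $\kappa=0$. The conditioning on a few terms in Step 2 is the familiar pinning argument, see \cite{RT}.

\begin{proposition}\label{weak}
There is a constant $\Lambda$ such that if $m\geq1$ and $\|\mu^{*m}\|_\infty\geq2^{-s}$, then some coset $a+W$ satisfies $\log|W|\leq\Lambda s$ and $\mu(a+W)\geq2^{-\Lambda s/m}$.
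\end{proposition}

\begin{proof}
We may assume that $m\geq2$. Put $\alpha=10^{-3}$ and $\beta=\alpha/2$, and let $\rho$ and $L_\beta$ be as in Corollary \ref{growth}. Choose an integer $M\geq2$ with
\begin{equation}\label{M}
(M/2)^\alpha>1+L_\beta M^\beta.
\end{equation}
Put $\Lambda=\max\{1000,M/\rho\}$ and $\omega(k)=\max\{1,(k/m)^\alpha\}$.

Consider all pairs $(W,y)$, where $W$ is a subgroup of $G$ and $y$ is a system in $G/W$ of some length $k\leq Mm$. With $\mu_W$ denoting the image of $\mu$ in $G/W$, define
$$\Psi(W,y)=\KL{\lambda}{\mu_W}+\Lambda\,\omega(k)\,\kappa+\frac{\log|W|}{m}.$$
By compactness some pair $(W,y)$ minimizes $\Psi$, and by (\ref{initial}) the minimum is at most $\Lambda s/m$. If $\kappa=0$, then $H(y_1)=0$ by Lemma \ref{basic}(iii). In that case $\lambda$ is concentrated on a single coset $a+W$, so $\KL{\lambda}{\mu_W}=-\log\mu(a+W)$, and the proposition follows. Assume from now on that $\kappa>0$.

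Minimality will be used as follows. Let $y'=(y'_1,\ldots,y'_l)$, with $2\leq l\leq Mm$, be any random sequence in $G/W$ whose terms all have law $\lambda$. Let $E$ be a random variable and let $U_E\leq G/W$ be subgroups such that the sum of $y'$ modulo $U_E$ is a function of $E$. For a value $e$ of $E$, let $\lambda_e$ be the average of the laws of the $l$ terms given $E=e$. Put
$$\Delta=\KL{y'|E}{\lambda^{\otimes l}},\qquad\xi=\Ex\,\KL{\lambda_E}{\lambda}.$$
Condition $y'$ on $E=e$, permute its terms uniformly at random, and reduce them modulo $U_e$. The result is a system in $(G/W)/U_e$. By (\ref{D1}), the first term of its $\Psi$ is on average at most $\KL{\lambda}{\mu_W}+\xi$. By (\ref{split}) and convexity, its parameter $\kappa$ is on average at most $\Delta/l-\xi$. In both estimates, reduction modulo $U_e$ can only decrease the quantity in question. Hence $0\leq\xi\leq\Delta/l$ and
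\begin{equation}\label{compare}
\Lambda\omega(k)\kappa\leq\Lambda\omega(l)\Big(\frac{\Delta}{l}-\xi\Big)+\xi+\frac{\Ex\log|U_E|}{m}\leq\Lambda\omega(l)\frac{\Delta}{l}+\frac{\Ex\log|U_E|}{m}.
\end{equation}
We take $U_E=0$ except in Step 1. If $U_E=0$ and $l\leq k$, then (\ref{compare}) implies
\begin{equation}\label{shorter}
\kappa\leq\Delta/l-\xi+\xi/1000.
\end{equation}
Note also that $\xi=I(y'_1:E)$ whenever all terms have the same law given $E$.

\medskip
\textit{Step 1: the system $y$ is $\rho$-free.} Let $x,E,U_E$ be as in (\ref{free}), and put $\bar x=x\bmod U_E$. Only the joint law of $x$ and $E$ matters, so we may take $E$ to be conditionally independent of $y$ given $x$. Split $y$ into its first $\lfloor k/2\rfloor$ terms and the rest. Each part determines $x$, and so has mutual information $I(x:E)$ with $E$. Form $y'$ by sampling the two parts independently, each from its conditional law given $(\bar x,E)$. The sum of $y'$ is congruent to that of $y$ modulo $U_E$. By (\ref{D1}), (\ref{D2}) and Lemma \ref{basic}(iii),
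\begin{align*}
\Delta&=t(\lfloor k/2\rfloor)+t(\lceil k/2\rceil)+2I(x:E)+H(\bar x|E)\\
&\leq k\kappa-H(x)+2I(x:E)+H(\bar x|E)=k\kappa+I(x:E)-H(x|\bar x,E).
\end{align*}
On the other hand, (\ref{compare}) gives $k\kappa\leq\Delta+(M/\Lambda)\Ex\log|U_E|$. This proves (\ref{free}).

\medskip
\textit{Step 2: we have $k>Mm/2$.} First take $y'=(y_1,y_1)$ and $E=y_1$. Then $\Delta/2=\xi=f(1)\leq k\kappa$, and (\ref{shorter}) shows that $k\geq1000$. Put $j=\lfloor k/100\rfloor$, so that $j\geq k/200$.

Next take $y'=(y_{2j+1},\ldots,y_k)$ and $E=(y_1,\ldots,y_{2j})$. Then $\Delta=t(k)-t(2j)\leq k\kappa$ and $\xi=t(2j+1)-t(2j)$. As $l\geq49k/50$, inequality (\ref{shorter}) gives $\xi\leq\kappa/40$. By Lemma \ref{basic}(i),
\begin{equation}\label{pinned}
t(2j)\leq j\kappa/20.
\end{equation}

Put $\delta=2f(j)-f(2j)\geq0$ and $g(i)=f(i)/i$. Since $g(j)-g(2j)=\delta/(2j)$, there is an $i$ with $j<i\leq2j$ and $g(i-1)-g(i)\leq\delta/(2j^2)$. Take $y'=(y_1,\ldots,y_i)$ and $E=y_1+\cdots+y_i$. Then $\Delta=t(i)+f(i)\leq k\kappa$, so $\xi\leq\Delta/i\leq100\kappa$. Also $\xi=I(y_1:E)\geq f(i)-f(i-1)$, whence
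$$\frac{\Delta}{i}-\xi\leq\frac{t(i)}{i}+(i-1)\big(g(i-1)-g(i)\big)\leq\frac{\kappa}{20}+\frac{\delta}{j}.$$
Now (\ref{shorter}) gives
\begin{equation}\label{delta}
\delta\geq17j\kappa/20.
\end{equation}

We use this deficit to build a better system of length $2k$. Let $u=y_1+\cdots+y_j$ and $v=y_{j+1}+\cdots+y_{2j}$. Given $(u,v)$, sample three sequences $R,R',Q$ independently, as follows. The sequence $R$ has the law of the $k-j$ terms of $y$ not occurring in $u$, conditioned on the value of $u$ alone. The sequence $R'$ is defined in the same way from $v$. The sequence $Q$ has the law of $(y_1,\ldots,y_{2j})$ conditioned on the value of $u+v$ alone. The concatenation $y'=(R,R',Q)$ has length $2k$, its terms have law $\lambda$, and its sum is twice the sum of $y$. Let $E$ be constant. We have $I(R:R')=I(u:v)\leq t(2j)$ and $I(Q:R,R')=f(2j)$. By (\ref{D2}) and Lemma \ref{basic}(iii),
$$\Delta\leq2t(k-j)+2t(2j)+f(2j)\leq2k\kappa+2t(2j)-\delta.$$
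Thus $\Delta/(2k)\leq(1-1/600)\kappa$ by (\ref{pinned}) and (\ref{delta}). If $2k\leq Mm$, then (\ref{compare}) gives $1\leq2^\alpha(1-1/600)$, which is false.

\medskip
\textit{Step 3: conclusion.} Take $y'=(y_1,\ldots,y_m)$ and $E=y_1+\cdots+y_m$. Then $\Delta=t(m)+f(m)$. Step 2, inequality (\ref{compare}), Step 1 and Corollary \ref{growth} give
$$(M/2)^\alpha\kappa\leq\omega(k)\kappa\leq\frac{t(m)+f(m)}{m}\leq(1+L_\beta M^\beta)\kappa.$$
This contradicts (\ref{M}).
\end{proof}

One more application of Lemma \ref{triple} reduces the order of the subgroup.

\begin{proof}[Proof of Theorem \ref{inverse}]
We may assume that $\eta\leq1$. Let $N$ be an integer, large in terms of $\eta$. If $k<4^N$, then $W=0$ works, because $\|\mu\|_\infty\geq\|\mu^{*k}\|_\infty$. Otherwise let $y$ be a system satisfying (\ref{initial}), so that $0\leq f\leq s$. One of the numbers $j=2^i\lfloor k/4^N\rfloor$ with $0\leq i<N$ satisfies $f(2j)-f(j)\leq s/N$. It also satisfies $t(2j)\leq2js/k\leq s/N$.

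Let $u=y_1+\cdots+y_j$, $v=y_{j+1}+\cdots+y_{2j}$ and $w=-u-v$. Then $I(u:v)\leq s/N$ and $I(u:w)=I(v:w)=f(2j)-H(v|u)\leq2s/N$. By Lemma \ref{triple} there are subgroups $U_v$ with $H(u\bmod U_v|v)=O(s/N)$ and $\Ex\log|U_v|\leq s+O(s/N)$.

Put $E=(v,u\bmod U_v)$. Let $s_e$ be the relative entropy, with respect to $\mu^{\otimes j}$, of the law of $(y_1,\ldots,y_j)$ given $E=e$. By (\ref{D1}), (\ref{split}) and (\ref{initial}),
$$\Ex\,s_E\leq js/k+t(2j)+H(u\bmod U_v|v)=O(s/N).$$
If $N$ is large enough, then some value $e$, with corresponding subgroup $U$, satisfies $\log|U|+\Lambda s_e\leq(1+\eta)s$. Given $E=e$ the sum $u$ is constant modulo $U$, so $\|\mu_U^{*j}\|_\infty\geq2^{-s_e}$. Proposition \ref{weak}, applied in $G/U$, gives a coset $a+W$ in $G$ with $\log|W|\leq\log|U|+\Lambda s_e\leq(1+\eta)s$ and $\mu(a+W)\geq2^{-\Lambda s_e/j}\geq2^{-2s/j}$. Since $j\geq k/(2\cdot4^N)$, the theorem follows.
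\end{proof}

\begin{proof}[Proof of Corollary \ref{asym}]
We may assume that $\eta\leq1$. Pl\"unnecke's inequality (see \cite{Petridis}) states that the $k$-fold sumset of $B$ has size at most $K^k|A|$ for all $k\geq1$. Let $k=\lfloor\eta\log|A|/(3\log K)\rfloor$. If $k=0$, then $|B|\leq K|A|\leq K^{1+3/\eta}$, and the trivial subgroup works. Otherwise the uniform measure on $B$ satisfies the hypothesis of Theorem \ref{inverse} with $s=(1+\eta/3)\log|A|$, and $s/k\leq(8/\eta)\log K$. Apply that theorem with $\eta/3$ in place of $\eta$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We call $|\sum_{a,\gamma}\mu(a)\nu(\gamma)\gamma(a)|$ the \textit{bias} of $(\mu,\nu)$, and we put $n=\log|G|$. The following lemma carries out the passage to long sums. The double use of H\"older's inequality in it is standard, see \cite{Bourgain}.

\begin{lemma}\label{step}
Let $K>0$ and $n\geq\max\{40K,10\log q\}$. If $(\mu,\nu)$ has bias at least $2^{-K}$, then one of $\mu$ and $\nu$ gives mass at least $2^{-O(\sqrt{nK})}$ to a subgroup of order at most $|G|^{4/5}$.
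\end{lemma}

\begin{proof}
Let $k=\lfloor\sqrt{n/(40K)}\rfloor\geq1$. Let $\mu'$ be the law of $a_1+\cdots+a_k-a_{k+1}-\cdots-a_{2k}$, where the $a_i$ are independent with law $\mu$. Define $\nu'$ on $\widehat G$ in the same way. By H\"older's inequality,
$$2^{-2kK}\leq\sum_\gamma\nu(\gamma)\Big|\sum_a\mu(a)\gamma(a)\Big|^{2k}=\sum_{a,\gamma}\mu'(a)\nu(\gamma)\gamma(a).$$
Repeating this in the other variable, we find that $(\mu',\nu')$ has bias at least $2^{-4k^2K}\geq2^{-n/10}$. By the Cauchy--Schwarz inequality and Parseval's identity, the square of this bias is at most
$$|G|\,\|\mu'\|_2^2\,\|\nu'\|_2^2\leq2^n\|\mu^{*k}\|_\infty\|\nu^{*k}\|_\infty.$$
By duality we may therefore assume that $\|\mu^{*k}\|_\infty\geq2^{-3n/5}$. Theorem \ref{inverse}, with $\eta=1/6$, gives a coset $a+W$ with $\log|W|\leq7n/10$ and $\mu(a+W)\geq2^{-O(n/k)}=2^{-O(\sqrt{nK})}$. This coset generates a subgroup of order at most $q|W|\leq|G|^{4/5}$.
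\end{proof}

When the bias is very close to $1$ there is a direct argument, of the kind used for matrices of low rank by Gavinsky and Lovett \cite{GL}.

\begin{lemma}\label{nearone}
There is a constant $c_0>0$ such that Theorem \ref{main} holds for $\epsilon=2^{-K}$ whenever $nK\leq c_0$.
\end{lemma}

\begin{proof}
We may assume that $n\geq1$. Let $\zeta$ be the most likely value of $\gamma(a)$ under $\mu\otimes\nu$, and let $1-p$ be its probability. Two independent samples of $\gamma(a)$ are distinct $q$-th roots of unity with probability at least $p$. Hence $4^{-K}\leq1-p(1-\cos(2\pi/q))$, and so $p=O(K)$.

Let $A'$ consist of those $a$ for which $\nu(\{\gamma:\gamma(a)\neq\zeta\})\leq\sqrt{K/n}$. By Markov's inequality $\mu(A')\geq1-O(\sqrt{nK})$, which is positive if $c_0$ is small. Choose $a_0,\ldots,a_d\in A'$, with $d\leq n$, such that the elements $a_i-a_0$ generate the same subgroup as $A'-a_0$. Let $B'$ consist of those $\gamma$ with $\gamma(a_i)=\zeta$ for all $i$. Then $\nu(B')\geq1-2\sqrt{nK}$, and $\gamma(a)=\zeta$ on $A'\times B'$. For small $c_0$ we get $\mu(A')\nu(B')\geq2^{-O(\sqrt{nK})}$.
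\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\epsilon=2^{-K}$. We argue by induction on $|G|$, with a sufficiently large constant $C$ on which the implied constants below do not depend. By Lemma \ref{nearone} we may assume that $nK>c_0$. If $n<\max\{40K,10\log q\}$, then $n=O(\sqrt{nK})$, and we may take for $A'$ and $B'$ single points of mass at least $2^{-n}$. Assume therefore that $n\geq\max\{40K,10\log q\}$.

For $A\subseteq G$ and $B\subseteq\widehat G$ let $\Sigma(A,B)=\sum_{a\in A,\gamma\in B}\mu(a)\nu(\gamma)\gamma(a)$. Put $\tau=1-2^{-K/10}$, and choose sets $A_1,B_1$ of positive mass that maximize
$$|\Sigma(A_1,B_1)|\big/\big(\mu(A_1)\nu(B_1)\big)^{1-\tau}.$$
The maximum is at least $2^{-K}$. Let $\mu_1$ and $\nu_1$ be $\mu$ and $\nu$ conditioned on $A_1$ and $B_1$. Then $(\mu_1,\nu_1)$ has bias at least $2^{-K}$, and
$$\mu(A_1)\nu(B_1)\geq2^{-K/\tau}\geq2^{-O(1+K)}\geq2^{-O(\sqrt{nK})}.$$

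Apply Lemma \ref{step} to $(\mu_1,\nu_1)$. By duality we may assume that there is a subgroup $W\leq G$ with $\log|W|\leq4n/5$ and $p=\mu_1(W)\geq2^{-O(\sqrt{nK})}$. The choice of $A_1$ and $B_1$ gives $|\Sigma(A_1\setminus W,B_1)|\leq(1-p)^{1-\tau}|\Sigma(A_1,B_1)|$. Hence
$$|\Sigma(A_1\cap W,B_1)|\geq\big(1-(1-p)^{1-\tau}\big)|\Sigma(A_1,B_1)|\geq(1-\tau)p\,|\Sigma(A_1,B_1)|.$$
Let $\mu_2$ be $\mu_1$ conditioned on $W$, and let $\nu_2$ be the image of $\nu_1$ under restriction of characters to $W$. The last inequality shows that $(\mu_2,\nu_2)$ has bias at least $(1-\tau)2^{-K}=2^{-11K/10}$.

We apply the induction hypothesis in $W$, and pull the resulting set of characters back to $\widehat G$. This gives sets $A',B'$ such that $\gamma(a)$ is constant on $A'\times B'$ and
$$-\log\big(\mu(A')\nu(B')\big)\leq C\sqrt{\tfrac45n\cdot\tfrac{11}{10}K}+O(\sqrt{nK})\leq\big(0.94\,C+O(1)\big)\sqrt{nK}.$$
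For large $C$ this is at most $C\sqrt{nK}$, as required.
\end{proof}

Finally we deduce Corollary \ref{MV} from Lemma \ref{step}, by a rank reduction modelled on those of \cite{NW,BDL}.

\begin{proof}[Proof of Corollary \ref{MV}]
Here $n$ is the dimension from the statement. Let $\zeta$ be a primitive $q$-th root of unity. For $T\subseteq\{1,\ldots,N\}$ and $r\in\mathbb{Z}_q$, let $n_r(T)$ be the least value of $\log|G|$ for which there are $a_i\in G$ and $\gamma_j\in\widehat G$ with $\zeta^{r\langle u_i,v_j\rangle}=\gamma_j(a_i)$ for all $i,j\in T$. This number is at most $n\log q$, it does not increase when $T$ shrinks, and it is either $0$ or at least $1$.

Suppose that $|T|\geq2q$. Then
$$\sum_{r\in\mathbb{Z}_q}\frac{1}{|T|^2}\sum_{i,j\in T}\zeta^{r\langle u_i,v_j\rangle}=\frac{q}{|T|}\leq\frac12.$$
Each $r$ with $n_r(T)=0$, and in particular $r=0$, contributes $1$. Thus some $r$ with $n_r(T)>0$ contributes at least $1/(2q)$ in absolute value. We claim that there is a set $T'\subseteq T$ with
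$$|T'|\geq2^{-O(\sqrt{n_r(T)})}|T|,\qquad n_r(T')\leq\tfrac45n_r(T).$$
If $n_r(T)\geq40\log(2q)$, apply Lemma \ref{step} to the laws of $a_i$ and $\gamma_i$ for uniform $i\in T$, and keep the indices that fall into the resulting subgroup. That subgroup, or its dual, can then replace $G$. Otherwise let $T'$ be a largest subset on which $a_i$ is constant. Then $|T'|\geq2^{-n_r(T)}|T|$, and $\gamma_j(a_i)=\gamma_j(a_j)=1$ for $i,j\in T'$, so $n_r(T')=0$. This proves the claim.

Start with $T=\{1,\ldots,N\}$ and apply the claim repeatedly until $|T|<2q$. For each $r$, the values $n_r(T)$ at the steps that use $r$ decrease geometrically. The process therefore stops, and it reduces $|T|$ by a total factor of at most $2^{O(\sqrt n)}$. Hence $N\leq2^{O(\sqrt n)}$.
\end{proof}

\end{document}
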